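# On linear sketches for functions of a sum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two sources hold binary vectors, and a terminal needs a Boolean function of their modulo-two sum. Kannan, Mossel, Sanyal and Yaroslavtsev conjectured that random linear sketches over $\mathbb F_2$ solve every such problem with nearly optimal one-way communication. It is shown that the conjecture is false. An explicit total function of $n$ bits is constructed for which simultaneous messages of $O(\log n)$ bits suffice, while every linear sketch needs $n^{1/2-\epsilon}$ bits. With polylogarithmic messages, the lower bound rises to $n^{1-\epsilon}$. The construction uses sums whose unwanted terms cancel in one characteristic but not in another. The exponential gap is shown to be the largest possible, up to the constant in the exponent. It is also shown that such a gap needs exactly two sources: for three or more, a protocol with $c$-bit messages yields a linear sketch of $O(c^4)$ bits.

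**Index Terms.** Function computation, linear sketches, XOR functions, communication complexity, field characteristic.

## I. Introduction

Linear codes are the natural tool when a terminal is interested only in the sum of several sources. Every source applies the same linear map, and the terminal adds the results. Körner and Marton [1] showed that this can be much cheaper than describing the sources. If the terminal needs only a function $f$ of the sum, a short random linear map often suffices. Such a map is called a *linear sketch*.

Montanaro and Osborne [2] showed that linear maps are optimal for deterministic one-way computation of $f(x+y)$, where $f$ is a total function on $\mathbb F_2^n$. Kannan et al. [3] conjectured that randomized linear sketches are likewise optimal, up to polylogarithmic factors, among randomized one-way protocols. They proved a version of this for uniformly distributed inputs, and verified the conjecture for several classes of functions.

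Li, Nguyen and Woodruff [4] had shown that streaming algorithms which handle extremely long streams can be replaced by linear sketches. Hosseini, Lovett and Yaroslavtsev [5] proved the conjectured statement for protocols with $\Omega(n)$ sources in place of two. Separations are known in neighbouring models. Kallaugher and Price [6] gave them for promise problems on restricted integer streams, and Podolskii and Sluch [7] for deterministic protocols and partial functions. To our knowledge, the conjecture of [3] has remained open.

In this paper, we disprove it with a conflict between characteristics, a theme of the work of Rai and Dey [8] on sum-networks. In their networks $\mathcal S_m$ and $\mathcal S_m^*$, a terminal adds the sums it receives and thereby counts some source symbols repeatedly. The resulting multiplicity makes the first network linearly solvable exactly when the characteristic divides $m-2$, and the second exactly when it does not. Thus two structures built from sums can require incompatible characteristics. Dougherty, Freiling and Zeger [9] had used such a conflict to show that linear network codes are insufficient.

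We need a large-scale form of this conflict, and take it from the set systems of Frankl and Wilson [10]. Alon [11] used their ranks in two characteristics to study Shannon capacity. Lubetzky and Stav [12] used them, together with the rank inequality for entrywise products that we also use, to separate linear from nonlinear index codes. Theirs is the closest technique to ours.

Our additional observation is that, for two bits, $x+y$ is nonzero in $\mathbb F_2$ exactly when $x-y$ is nonzero in $\mathbb F_p$. If $f$ asks only whether the sum vanishes on a set of coordinates, two sources may therefore work in any characteristic. A linear sketch is confined to characteristic two.

### A. Contributions and organization of the paper

Section II gives the model.

- In Section III, we turn a pair of low-rank matrices in different characteristics into a total function with a short protocol and no short linear sketch (Theorem 1). This gives an exponential counterexample to the conjecture (Theorem 3).
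- In Section IV, we show that the gap is never more than exponential (Theorem 6). We then show that it is polynomial for three or more sources (Theorem 8). This reduces the number of sources required in [5] from $\Omega(n)$ to three, at the price of a fourth power.
- In Section V, we extend the counterexample to every finite abelian group (Theorem 10). We also derive consequences for short streams (Corollary 11) and for codes with disjoint recovery sets (Theorem 12).

Section VI lists the questions that remain.

## II. System model

Logarithms are to base two, and $[N]=\{1,\dots,N\}$. Let $f:\mathbb F_2^n\to\{0,1\}$. All parties share a random string, and the output must be correct with probability at least $2/3$ for every input.

A *linear sketch of length $r$* is a random pair $(P,D)$, where $P\in\mathbb F_2^{r\times n}$ and $D:\mathbb F_2^r\to\{0,1\}$, such that
$$\Pr[D(Pz)=f(z)]\ge 2/3\quad\text{for every } z.$$
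The decoder $D$ is arbitrary. The least possible $r$ is denoted by $R^{\rm lin}(f)$.

In a *simultaneous protocol*, two sources hold $x,y\in\mathbb F_2^n$. Each sends one message to a terminal, which outputs $f(x+y)$. The least total message length is $R^{\parallel}(f)$.

In a *one-way protocol with $k$ sources*, source $i$ holds $x_i\in\mathbb F_2^n$. The first $k-1$ sources each broadcast $c$ bits, in order, and the last outputs $f(x_1+\dots+x_k)$. The least possible $c$ is $R_k(f)$.

It is immediate that
$$R_2(f)\le R^{\parallel}(f)\le 2R^{\rm lin}(f),\qquad R_k(f)\le R^{\rm lin}(f).$$
The conjecture of [3] asserts that $R^{\rm lin}(f)\le R_2(f)\cdot(\log n)^{O(1)}$ for every $f$.

Let $p$ and $\ell$ be distinct primes, with $p$ odd. A *$(p,\ell)$-pair of order $N$ and ranks $(a,b)$* consists of matrices $U\in\mathbb F_p^{N\times N}$ and $V\in\mathbb F_\ell^{N\times N}$ such that:

1. $\operatorname{rank}U\le a$ and $\operatorname{rank}V\le b$;
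2. all diagonal entries of $U$ and $V$ are nonzero;
3. for all $i\ne j$, at least one of $U_{ij}$ and $V_{ij}$ is zero.

## III. Functions with no short linear sketch

We give two constructions. The first produces a function from a pair, and the second produces pairs.

**Construction $C_1$:** *A function from a $(p,2)$-pair.* Let $(U,V)$ have order $N$. Put $t=\lceil\log N\rceil$, and fix a surjection $\iota:\mathbb F_2^t\to[N]$. The input consists of an address $\alpha\in\mathbb F_2^t$ and a vector $z\in\mathbb F_2^N$, so $n=N+t$. Define
$$f_U(\alpha,z)=1\iff z_j=1\text{ for some } j \text{ with } U_{\iota(\alpha),j}\ne0 .$$
This is a total function.

**Theorem 1.** *If $(U,V)$ is a $(p,2)$-pair of order $N$ and ranks $(a,b)$, then*

*(i) $R^{\parallel}(f_U)\le 2\lceil\log N\rceil+2\lceil a\log p\rceil$;*

*(ii) $R^{\rm lin}(f_U)\ge N/(3b)$.*

*Proof.* (i) Write $U_{ij}=\langle u_i,v_j\rangle$ with $u_i,v_j\in\mathbb F_p^a$. Let the sources hold $(\alpha',x)$ and $(\alpha'',y)$, and let $z=x+y$ over $\mathbb F_2$. The shared randomness consists of independent uniform $c_1,\dots,c_N\in\mathbb F_p$.

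The sources send their addresses and, reading their bits as the elements $0,1$ of $\mathbb F_p$, the vectors
$$X=\sum_j c_jx_jv_j,\qquad Y=\sum_j c_jy_jv_j .$$
The terminal finds $i=\iota(\alpha'+\alpha'')$ and computes
$$\langle u_i,X-Y\rangle=\sum_j c_j\,(x_j-y_j)\,U_{ij}. \tag{1}$$
It outputs 1 if this is nonzero.

The factor $x_j-y_j$ is nonzero exactly when $z_j=1$. If $f_U=0$, every term of (1) vanishes. If $f_U=1$, some $c_j$ has a nonzero coefficient, so (1) is uniform in $\mathbb F_p$. The error probability is at most $1/p\le1/3$.

(ii) Let $(P,D)$ be a linear sketch of length $r$. Let $P_1,\dots,P_N$ be the columns of $P$ that multiply $z$, and put $Z_i=\{j:U_{ij}=0\}$. Note that $i\notin Z_i$. Call $i$ *visible* if
$$P_i\notin\operatorname{span}\{P_j:j\in Z_i\}.$$

Fix $i$ and an address $\alpha$ with $\iota(\alpha)=i$. Let $z$ be uniform among the vectors supported in $Z_i$, independently of $(P,D)$. With $e_i$ the $i$-th unit vector, we always have
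$$f_U(\alpha,z)=0,\qquad f_U(\alpha,z+e_i)=1 .$$

Condition on a value of $(P,D)$ for which $i$ is not visible. The sketches of these two inputs are then uniform on the same coset of $\operatorname{span}\{P_j:j\in Z_i\}$. Hence the two conditional error probabilities add up to 1. The two unconditional error probabilities add up to at most $2/3$. So $i$ is visible with probability at least $1/3$.

By averaging, we can fix a value of $P$ whose set $I$ of visible indices has size at least $N/3$. For each $i\in I$, choose $\lambda_i\in\mathbb F_2^r$ with $\langle\lambda_i,P_i\rangle=1$ and $\langle\lambda_i,P_j\rangle=0$ for all $j\in Z_i$. The $I\times I$ matrix $M_{ij}=\langle\lambda_i,P_j\rangle$ has rank at most $r$.

Let $i\ne j$ be in $I$. If $U_{ij}=0$, then $M_{ij}=0$. Otherwise $V_{ij}=0$. Thus the entrywise product $(M_{ij}V_{ij})_{i,j\in I}$ is diagonal, with nonzero diagonal entries. It is a submatrix of the Kronecker product $M\otimes V$, so
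$$N/3\le|I|\le rb. \qquad\blacksquare$$

*Remark 1.* The protocol has one-sided error. For a sketch with error $1/2-\gamma$, the same argument gives $r\ge2\gamma N/b$.

**Construction $C_2$:** *Pairs from set intersections.* Let $q$ be a power of $\ell$, and let $m\ge s$. Index rows and columns by the $s$-subsets of $[m]$, so that $N=\binom ms$. Put
$$V_{AB}=\binom{|A\cap B|}{q-1}\bmod \ell .$$
There are two versions:

(a) $s=2q-1$ and $U_{AB}=\big(|A\cap B|-(q-1)\big)\bmod p$;

(b) $s=pq-1$ and $U_{AB}=\binom{|A\cap B|}{p-1}\bmod p$.

Both come from the intersection theorems of [10]. We include the verification.

**Lemma 2.** *Construction $C_2$ gives a $(p,\ell)$-pair with $b=\binom m{q-1}$. One can take $a=m+1$ in version (a), and $a=\binom m{p-1}$ in version (b).*

*Proof.* The number $\binom{|A\cap B|}{w}$ counts the $w$-sets contained in both $A$ and $B$. The matrix of these numbers therefore has rank at most $\binom mw$ over every field. This gives the rank bounds.

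By Lucas' theorem, $V_{AB}\ne0$ if and only if $|A\cap B|\equiv-1\pmod q$. This holds on the diagonal in both versions.

In version (a), the diagonal entries of $U$ equal $q$, which is nonzero modulo $p$. If $A\ne B$ and $V_{AB}\ne0$, then $|A\cap B|=q-1$, so $U_{AB}=0$.

In version (b), $U_{AB}\ne0$ if and only if $|A\cap B|\equiv-1\pmod p$. Both entries are therefore nonzero exactly when $|A\cap B|\equiv-1\pmod{pq}$, that is, when $A=B$. $\blacksquare$

For example, take version (a) with $p=3$ and $q=\ell=2$. The coordinates of $z$ are the triples in $[m]$, and the address names a triple $A$. The function asks whether the support of $z$ contains a triple $B$ with $|A\cap B|\ne1$. By Theorem 1, it has a protocol of $O(m)$ bits but needs a sketch of $\Omega(m^2)$ bits. Larger values of $q$ give our main result.

**Theorem 3.** *Fix $\epsilon>0$. For each of the following statements, there are explicit total functions $f:\mathbb F_2^n\to\{0,1\}$ satisfying it, for infinitely many $n$.*

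*(i) $R^{\parallel}(f)=O(\log n)$ and $R^{\rm lin}(f)\ge n^{1/2-\epsilon}$.*

*(ii) $R^{\parallel}(f)=(\log n)^{O(1)}$ and $R^{\rm lin}(f)\ge n^{1-\epsilon}$.*

*(iii) $R^{\parallel}(f)\le 2^{O(\sqrt{\log n\log\log n})}$ and $R^{\rm lin}(f)\ge n\,2^{-O(\sqrt{\log n\log\log n})}$.*

*The constants in (i) and (ii) depend on $\epsilon$. In particular, the conjecture of [3] is false.*

*Proof.* Take $\ell=2$, let $q$ run through the powers of two, and apply Theorem 1 to the pairs of Lemma 2. We use $N\le n\le2N$ and $(m/w)^w\le\binom mw\le(em/w)^w$.

(i) Use version (a) with $p=3$ and $m=Kq$, where $K\ge4$ is a fixed integer. Then
$$N\ge(K/2)^{2q-1},\qquad b\le\binom mq\le(eK)^q .$$
So $a=m+1=O(\log N)$, and
$$\limsup_{q\to\infty}\frac{\log b}{\log N}\le\frac{\log(eK)}{2\log(K/2)} .$$
The right side is less than $1/2+\epsilon$ when $K$ is large enough.

(ii) Use version (b) with a fixed odd prime $p$ and $m=2pq$. Then $N\ge2^{pq-1}$ and $b\le(2ep)^q$. So $a\le m^{p-1}=(\log N)^{O(1)}$, and
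$$\limsup_{q\to\infty}\frac{\log b}{\log N}\le\frac{\log(2ep)}{p}.$$
The right side is less than $\epsilon$ when $p$ is large enough.

(iii) Use version (b) with a prime $p\in(q,2q)$ and $m=s^2$. Then $s^s\le N\le s^{2s}$, so $\log N=\Theta(q^2\log q)$. Both $a$ and $b$ are at most $m^{2q}=2^{O(q\log q)}$, and $q\log q=\Theta(\sqrt{\log N\log\log N})$. $\blacksquare$

## IV. Linear sketches from one-way protocols

We now bound the gap from above. The *density* of $A\subseteq\mathbb F_2^n$ is $|A|/2^n$. Write
$$\chi_\xi(z)=(-1)^{\langle\xi,z\rangle},\qquad \hat h(\xi)=\mathbb E_z\,h(z)\chi_\xi(z),\qquad \nu_A(\xi)=\mathbb E_{a\in A}\,\chi_\xi(a).$$
Averaging a function over its translates by $A$ multiplies its Fourier coefficients by $\nu_A$. If $A$ has density $\delta$, Parseval's identity gives $\sum_\xi\nu_A(\xi)^2=1/\delta$.

The first step, fixing a typical transcript, follows [5].

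**Lemma 4.** *Let $k\in\{2,3\}$ and $c=R_k(f)$, and let $\mu$ be a distribution on $\mathbb F_2^n$. There are sets $A_1,\dots,A_{k-1}$, whose densities have product at least $2^{-(k-1)c}/20$, and a function $h:\mathbb F_2^n\to\{0,1\}$, such that*
$$g(z)=\mathbb E_{a_i\in A_i}\,h(z+a_1+\dots+a_{k-1})$$
*satisfies $\mathbb E_{z\sim\mu}|g(z)-f(z)|\le0.36$.*

*Proof.* Draw $z$ from $\mu$. Give the first $k-1$ sources independent uniform inputs, and give the last source the input that makes the sum equal to $z$. Fix the shared randomness so that the error probability is at most $1/3$.

The transcript is independent of $z$. Each of its at most $2^{(k-1)c}$ values is produced by a product set $A_1\times\dots\times A_{k-1}$. Transcripts of probability less than $2^{-(k-1)c}/20$ have total probability at most $1/20$. So some other transcript has conditional error at most $(1/3)/(19/20)<0.36$.

Let $h$ be the output of the last source on that transcript, as a function of its input. The conditional error is exactly $\mathbb E_\mu|g-f|$. $\blacksquare$

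**Lemma 5.** *Suppose that for every distribution $\mu$ there are $P\in\mathbb F_2^{r\times n}$ and $\varphi:\mathbb F_2^r\to[0,1]$ with $\mathbb E_{z\sim\mu}|\varphi(Pz)-f(z)|\le0.4$. Then $R^{\rm lin}(f)=O(r)$.*

*Proof.* A decoder that outputs 1 with probability $\varphi(Pz)$ has error at most $0.4$ under $\mu$. Hence so does some deterministic decoder. By the minimax theorem, there is a random pair $(P,D)$ with error at most $0.4$ on every input. Take the majority of a constant number of independent copies. $\blacksquare$

The next bound uses the standard method of sampling characters; see Grolmusz [13].

**Theorem 6.** *For every $f$, $R^{\rm lin}(f)=O(2^{R_2(f)})$.*

*Proof.* Fix $\mu$ and apply Lemma 4 with $k=2$. Let $\delta\ge2^{-c}/20$ be the density of $A_1$. By the Cauchy–Schwarz inequality,
$$\Lambda:=\sum_\xi|\hat g(\xi)|=\sum_\xi|\hat h(\xi)|\,|\nu_{A_1}(\xi)|\le\delta^{-1/2}.$$
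If $\Lambda=0$, then $g$ is constant and no sketch is needed. Otherwise draw $r=\lceil625/\delta\rceil$ independent vectors $\xi_i$ from the distribution $|\hat g|/\Lambda$, and put
$$\tilde g=\frac\Lambda r\sum_{i=1}^r\operatorname{sign}\big(\hat g(\xi_i)\big)\,\chi_{\xi_i}.$$

For each $z$, the variable $\tilde g(z)$ has mean $g(z)$ and variance at most $\Lambda^2/r\le1/625$. So some choice of the $\xi_i$ has $\mathbb E_\mu|\tilde g-g|\le0.04$. Truncating $\tilde g$ to $[0,1]$ does not increase this error. The result depends only on $r$ parities of $z$, and Lemma 5 applies. $\blacksquare$

The functions of Theorem 3(i) have $R^{\rm lin}(f)=2^{\Omega(R_2(f))}$. Theorem 6 shows that only the constant in this exponent can be improved.

With three sources, $g$ is an average over two dense sets, and is much smoother. The following lemma is a form of the almost-periodicity theorem of Croot and Sisask [14], as developed by Sanders [15] and by Schoen and Sisask [16]. Hatami, Hosseini and Lovett [17] applied results of this kind to deterministic protocols.

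**Lemma 7.** *Let $d\ge1$ be an integer, and let $A,B\subseteq\mathbb F_2^n$ have densities whose product is at least $2^{-d}$. Let $h:\mathbb F_2^n\to[0,1]$ and $g(z)=\mathbb E_{a\in A,\,b\in B}\,h(z+a+b)$. There are a matrix $P$ with $O(d^4)$ rows and a $[0,1]$-valued function $\varphi$ such that $|g(z)-\varphi(Pz)|\le0.04$ for every $z$.*

A proof is given in Appendix A for completeness.

**Theorem 8.** *For every $f$ and every $k\ge3$,*
$$R_k(f)\le R^{\rm lin}(f)=O\big((R_k(f)+1)^4\big),$$
*with an absolute implied constant.*

*Proof.* The third source can simulate all later sources on zero inputs, so $c:=R_3(f)\le R_k(f)$. For any $\mu$, apply Lemma 4 and then Lemma 7 with $d=2c+5$. The resulting $P$ and $\varphi$ satisfy the hypothesis of Lemma 5. $\blacksquare$

Combining this with Theorem 3(ii) gives the following.

**Corollary 9.** *For every $\epsilon>0$, there are total functions with $R_2(f)=(\log n)^{O(1)}$ and $R_3(f)\ge n^{1/4-\epsilon}$, for infinitely many $n$.*

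## V. Some consequences of the results

### A. Other alphabets

Let $G$ be a nontrivial finite abelian group. A linear sketch for $f:G^n\to\{0,1\}$ is a random homomorphism from $G^n$ to a finite abelian group $Q$, followed by an arbitrary decoder. Its length is the largest value of $\log|Q|$.

**Theorem 10.** *Theorem 3(i) holds with $G$ in place of $\mathbb F_2$, with constants that also depend on $G$.*

*Proof.* Let $\ell$ be a prime dividing $|G|$, and let $p\ne\ell$ be an odd prime. Use version (a) of Construction $C_2$, with $q$ a power of $\ell$ and $m=Kq$. In Construction $C_1$, take the address in $G^t$ and replace the condition $z_j=1$ by $z_j\ne0$.

For the protocol, use independent uniformly random functions $c_j:G\to\mathbb F_p$. The sources send their addresses and the vectors
$$\sum_jc_j(x_j)v_j,\qquad \sum_jc_j(-y_j)v_j .$$
The difference $c_j(x_j)-c_j(-y_j)$ is zero when $x_j+y_j=0$, and uniform otherwise. So the proof of Theorem 1(i) applies.

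For the lower bound, restrict each $z_j$ to a fixed subgroup of order $\ell$. On these vectors, a homomorphism is an $\mathbb F_\ell$-linear map into $\{w\in Q:\ell w=0\}$. This space has dimension at most $\log|Q|$. So the proof of Theorem 1(ii) applies over $\mathbb F_\ell$. The estimates for $N$, $a$ and $b$ are unchanged. $\blacksquare$

### B. Short streams

Suppose that a vector in $\mathbb F_2^n$ starts at zero and is modified by a stream of coordinate flips. A streaming algorithm has $\sigma$ bits of state and free access to a random string. In [5], a sketch of length $O(\sigma)$ is obtained from any algorithm that handles $\Omega(n^2)$ flips. Much shorter streams suffice for a polynomial bound.

**Corollary 11.** *If such an algorithm computes $f$ with error at most $1/3$ on every stream of at most $3n$ flips, then $R^{\rm lin}(f)=O((\sigma+1)^4)$.*

*Proof.* Three sources feed their inputs to the algorithm in turn, and pass on its state. Thus $R_3(f)\le\sigma$, and Theorem 8 applies. $\blacksquare$

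### C. Codes with disjoint recovery sets

The same conflict between characteristics applies to a storage problem. A binary code is a *$k$-PIR code* if each of its $n$ message bits is determined by each of $k$ pairwise disjoint sets of code bits [18].

For $k\ge3$, Rao and Vardy [19] proved that linear codes need redundancy $\Omega(\sqrt n)$. Hollmann and Luhaäär [20] examined whether nonlinear codes can do better at small lengths, and left this open. They can do much better at large lengths. For $k=3$, the construction below is a short step from [12]. The use of many primes follows Alon and Lubetzky [21].

**Theorem 12.** *For every fixed $k$, there are systematic binary $k$-PIR codes with redundancy $2^{O(\sqrt{\log n\log\log n})}$.*

*Proof.* Let $y$ be the least integer such that $s=y^2$ satisfies $s^s\ge n$. Then $y=O(\sqrt{\log n/\log\log n})$. Put $m=s^2$, and index the message bits $x_A$ by distinct $s$-subsets of $[m]$.

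For large $n$, we can choose $k-1$ primes in $(y,2y]$. For each chosen prime $p$, define
$$U^{(p)}_{AB}=1-(s-|A\cap B|)^{p-1}\bmod p .$$
Each row is a polynomial of degree less than $p$ in the indicator vector of $B$. Hence the rank is at most $(m+1)^{p-1}$. Store $x$ itself and, in a separate block for each $p$, the products modulo $p$ of $x$ with a basis of the row space. The redundancy is $2^{O(y\log y)}$, as required.

The entry $U^{(p)}_{AB}$ is 1 if $p$ divides $s-|A\cap B|$, and 0 otherwise. So $x_A$ is determined by block $p$ together with the bits $x_B$ for which $B\ne A$ and $p\mid s-|A\cap B|$.

For $B\ne A$, we have $1\le s-|A\cap B|\le y^2$, so at most one chosen prime divides this number. The $k-1$ recovery sets are therefore disjoint. The position of $x_A$ itself is the $k$-th recovery set. $\blacksquare$

## VI. Discussion

Whether linear sketches are nearly optimal for functions of a binary sum depends on the number of sources. Two sources can locate their disagreements in any characteristic, and this can save an exponential factor. For three or more sources, the saving is at most polynomial.

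Three questions are not settled here. We do not know whether the exponent four in Theorem 8 can be reduced to one. Our counterexamples have short simultaneous protocols, so they do not decide whether $R_2(f)$ and $R^{\parallel}(f)$ are polynomially related. Finally, they are easy for adaptive parity queries, which can read the address first. They therefore leave open the randomized form of the correspondence in [17] between interactive protocols and parity decision trees.

## Appendix A: Proof of Lemma 7

We use Chang's lemma [22], [23] in the following form. *If $T\subseteq\mathbb F_2^n$ has density $\theta$, then $\{\xi:|\nu_T(\xi)|\ge1/2\}$ spans a space of dimension at most $8\ln(1/\theta)$.*

Let $\delta_A$ and $\delta_B$ be the densities of $A$ and $B$. Each is at least $2^{-d}$. Put
$$J=d+6,\qquad \eta=\frac1{200J},\qquad K=\lceil4d/\eta^2\rceil=O(d^3).$$
Write $\|F\|=(\mathbb E_z|F(z)|^{2d})^{1/(2d)}$ and $(\tau_tF)(z)=F(z+t)$. Each $\tau_t$ is an involution and preserves this norm.

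**Claim 1.** *Let $F(z)=\mathbb E_{a\in A}h(z+a)$. There is a set $T$ of density at least $2^{-dK-1}$ such that $\|\tau_tF-F\|\le2\eta$ for all $t\in T$.*

*Proof.* For $\mathbf a\in(\mathbb F_2^n)^K$, put $F_{\mathbf a}(z)=\frac1K\sum_ih(z+a_i)$. If $\mathbf a$ is uniform in $A^K$, Hoeffding's inequality gives
$$\Pr[|F_{\mathbf a}(z)-F(z)|>w]\le2e^{-2Kw^2}$$
for every $z$ and every $w>0$. Integrating, and averaging over $z$,
$$\mathbb E_{\mathbf a}\|F_{\mathbf a}-F\|^{2d}\le\frac{2\,d!}{(2K)^d}\le(d/K)^d\le(\eta/2)^{2d}.$$
By Markov's inequality, $\mathcal L=\{\mathbf a\in A^K:\|F_{\mathbf a}-F\|\le\eta\}$ contains at least half of $A^K$. Its density in $(\mathbb F_2^n)^K$ is therefore at least $2^{-dK-1}$.

By averaging, there is a tuple $\mathbf a$ for which
$$T_0=\{t:\mathbf a+(t,\dots,t)\in\mathcal L\}$$
has at least this density. Since $F_{\mathbf a+(t,\dots,t)}=\tau_tF_{\mathbf a}$, every $t\in T_0$ satisfies $\|F_{\mathbf a}-\tau_tF\|\le\eta$. Fix $t_0\in T_0$ and take $T=T_0+t_0$. The claim follows from the triangle inequality. $\blacksquare$

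**Claim 2.** *Let $g_1(z)=\mathbb E\,g(z+t_1+\dots+t_J)$, where the $t_i$ are independent and uniform in $T$. Then $|g_1(z)-g(z)|\le0.02$ for every $z$.*

*Proof.* We have $g(z)=\mathbb E_{b\in B}F(z+b)$. For $t\in T$, Jensen's inequality and Claim 1 give
$$|g(z+t)-g(z)|\le\Big(\mathbb E_{b\in B}|(\tau_tF-F)(z+b)|^{2d}\Big)^{1/(2d)}\le\delta_B^{-1/(2d)}\,2\eta\le4\eta .$$
Applying this $J$ times gives the bound $4J\eta=0.02$. $\blacksquare$

Let $W$ be the span of $\{\xi:|\nu_T(\xi)|\ge1/2\}$. By Chang's lemma, $\dim W=O(dK)=O(d^4)$. Let the rows of $P$ be a basis of $W$, and let $g_2$ be the average of $g_1$ over the cosets of $W^\perp$. Then $g_2(z)=\varphi(Pz)$ for some $[0,1]$-valued function $\varphi$.

The Fourier coefficients of $g_2$ agree with those of $g_1$ on $W$ and vanish elsewhere. Using $|\hat h|\le1$, the Cauchy–Schwarz inequality and Parseval's identity, we obtain
$$|g_1(z)-g_2(z)|\le\sum_{\xi\notin W}|\hat h(\xi)|\,|\nu_A(\xi)|\,|\nu_B(\xi)|\,|\nu_T(\xi)|^J\le2^{-J}(\delta_A\delta_B)^{-1/2}\le2^{-6}<0.02 .$$
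Together with Claim 2, this proves the lemma. $\blacksquare$
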